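\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tp}{\mathsf{T}}

\title{\textbf{Attaining the Belief Propagation Accuracy\\ in General Sparse Block Models}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{0.85\textwidth}
This paper concerns the accuracy that an efficient algorithm can reach in the sparse stochastic block model. The cavity method predicts its value: it is the accuracy of Belief Propagation on the limiting tree when a vanishing fraction of the labels is revealed. Chin and Sly \cite{CS20,CS21} reached this value when the signal to noise ratio is large. We show that it can be reached, to any precision, in $O(n\log n)$ operations for any number of communities, any community sizes, any positive connectivity matrix, and all but countably many values of the average degree. The same holds for every sparse planted model with finitely many labels and positive weights. The output is a list of bounded size in general, and a single partition for symmetric and for generic block models. The main step is a dichotomy. Either a few revealed labels have no effect on the current fixed point, or repeated squaring of a covariance matrix extracts new information from the graph.
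\end{minipage}
\end{center}

\section{Introduction}

\subsection{Background}

In the sparse stochastic block model, each of $n$ vertices receives a hidden label $\sigma_u\in[q]$, drawn independently from a distribution $p$. Each pair $u,v$ is then joined independently with probability $Q(\sigma_u,\sigma_v)/n$, where $Q$ is a fixed symmetric matrix. Degrees are bounded on average, so only a fraction of the labels can be recovered. In the \emph{symmetric} model, $p$ is uniform and $Q$ has entries $a$ on the diagonal and $b$ elsewhere. We then write
\[ d=\frac{a+(q-1)b}{q},\qquad \lambda=\frac{a-b}{qd}. \]
Decelle, Krzakala, Moore and Zdeborov\'a \cite{DKMZ} made two predictions about efficient algorithms. The first is that they beat random guessing above the Kesten--Stigum threshold $\lambda^2d=1$. The second is that their best accuracy is that of Belief Propagation started from an infinitesimal bias towards the truth. This accuracy is expected to fall below the information-theoretic optimum in some models, even when it is nontrivial \cite{RSZ}. It is therefore the natural target for a theorem that covers all parameters.

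Algorithms confirming the first prediction are known in great generality \cite{Mas,MNS18,BLM,AS}, and Liu, Mohanty and Raghavendra \cite{LMR} extended them to planted constraint satisfaction problems. They give a positive correlation with the labels, without identifying the best one. Much less is known about the second prediction. For two symmetric communities, Mossel, Neeman and Sly \cite{MNS16} gave an optimal algorithm when $\lambda^2d$ is large, and Yu and Polyanskiy \cite{YP} extended this to all $\lambda^2d>1$. Chin and Sly treated $q$ symmetric communities in \cite{CS20} and general connectivity matrices in \cite{CS21}, again at large signal to noise ratio. Gu and Polyanskiy \cite{GP} proved the required statement on trees in a much wider range. Their algorithm, however, assumes an initial estimator whose confusion matrix has full rank and a dominant diagonal.

The algorithms in this second group take one initial estimate and improve it by Belief Propagation. In general a single initial estimate from the spectrum of the graph is not enough. For an illustration, take $p=(\frac14,\frac14,\frac12)$, and let every vertex have large expected degree $d$, with two thirds of its neighbors in its own half $\{1,2\}$ or $\{3\}$. Suppose that labels $1$ and $2$ play symmetric roles, and that the eigenvalue separating them has square $5d/6$. This eigenvalue is below the Kesten--Stigum threshold, so spectral methods find only the two halves. Belief Propagation started there preserves the symmetry between $1$ and $2$. Yet the subgraph on the first half has degree $2d/3<5d/6$, and is above its own threshold. A general algorithm must be able to break symmetries again after Belief Propagation has converged. We give such an algorithm.

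\subsection{Main Definitions}

The proof works for a wider class of models at little extra cost. Fix a distribution $p$ on $[q]$ with positive entries, an arity $k\ge2$, a finite set $\Omega$ of types, and weights $\psi_\omega:[q]^k\to(0,\infty)$ for $\omega\in\Omega$.

\begin{defn}
Let $\sigma_1,\dots,\sigma_n$ be independent with law $p$. In a \emph{sample of weight $t$}, the number of factors of type $\omega$ on the tuple $(u_1,\dots,u_k)\in[n]^k$ is Poisson with mean
\[ t\,\psi_\omega(\sigma_{u_1},\dots,\sigma_{u_k})/n^{k-1}, \]
independently over types and tuples given $\sigma$.
\end{defn}

The algorithm knows $p$ and the weights, and it sees a sample of weight $1$. The block model with positive matrix $Q$ corresponds to $k=2$ and the single weight $Q/2$; we pass from Poisson to Bernoulli edges in Section \ref{sec:select}. Other examples are hypergraph block models, block models with labeled edges, and planted constraint satisfaction problems with noise. The \emph{accuracy} of $\tau\in[q]^n$ is the fraction of vertices with $\tau_u=\sigma_u$.

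The neighborhood of a typical vertex in a sample of weight $t$ converges to the following tree $T_t$. The root $\rho$ has a label with law $p$. Consider a vertex with label $i$, a type $\omega$, a position $j\in[k]$, and $x\in[q]^k$ with $x_j=i$. The vertex occupies position $j$ in a Poisson number of child factors of type $\omega$ whose vertices have labels $x$, and this number has mean $t\psi_\omega(x)\prod_{l\ne j}p(x_l)$. The other vertices of these factors are its children. We write $|v|$ for the depth of a vertex $v$. To observe $T_t$ is to see the tree with its types and positions, but without the labels.

\begin{defn}
Make each vertex of $T_t$ a \emph{seed} independently with probability $s$, and reveal the labels of the seeds. Set
\[ \alpha(t,s)=\E\max_i\Prob(\sigma_\rho=i\mid T_t,\text{ seeds}),\qquad \alpha(t)=\lim_{s\downarrow0}\alpha(t,s). \]
We call $\alpha(1)$ the \emph{Belief Propagation accuracy}, and we write $\alpha(1-)=\sup_{t<1}\alpha(t)$.
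\end{defn}

Thus $\alpha(1,s)$ is the accuracy of Belief Propagation, and of the best local algorithm, when $sn$ random labels are given \cite{KMS,ZMZ}. By thinning, $\alpha(t,s)$ is nondecreasing in both arguments. In particular, if all weights are multiplied by a common factor, then $\alpha(1-)=\alpha(1)$ for all but countably many values of that factor.

In the symmetric block model, let $E_m$ be the optimal probability of guessing $\sigma_\rho$ from the first $m$ levels of $T_1$ and the labels on level $m$, and let $E_\infty=\lim_m E_m$. Define $\tilde E_m(\eta)$ in the same way when each of these labels is kept with probability $\eta$ and is otherwise replaced by a uniform label.

\subsection{Main Results}

\begin{thm}\label{thm:main}
For every model as above and every $\delta>0$, there is a randomized algorithm with the following property. With probability at least $1-\delta-o(1)$, it uses $O(n\log n)$ arithmetic operations and returns a list of $O(1)$ labelings, one of which has accuracy at least $\alpha(1-)-\delta$. If it is also given the labels of a sufficiently large constant number of uniformly random vertices, it can return a single such labeling.
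\end{thm}

Some ambiguity in the output is unavoidable, since the model may have symmetries. For most block models it is only the usual renaming of communities.

\begin{thm}\label{thm:sbm}
Theorem \ref{thm:main} holds for the block model with any positive matrix $Q$. Suppose in addition that $Q$ is invertible, and either that the model is symmetric or that the $2^q$ subset sums of $p$ are distinct. Then the algorithm needs no labels to return a single labeling whose accuracy, after a permutation of $[q]$, is at least $\alpha(1-)-\delta$.
\end{thm}

No estimator in the symmetric model has expected accuracy above $E_\infty+o(1)$, even after a permutation \cite{CS20,GP}. The next theorem shows that optimal recovery depends only on a question about trees.

\begin{thm}\label{thm:sym}
In the symmetric model with $a,b>0$ and $\lambda^2d>1$, there is $\eta>0$ such that $\alpha(1-)\ge\sup_m\tilde E_m(\eta)$. Hence, if $\tilde E_m(\eta)\to E_\infty$ for every $\eta>0$, the algorithm of Theorem \ref{thm:sbm} is within $\delta$ of the optimal accuracy.
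\end{thm}

By \cite[Theorem 1]{GP}, this convergence holds whenever $\lambda^2d>1+C\max\{\lambda,1/q\}\log q$, for an absolute constant $C$. So in that range no assumption on an initial estimator is needed. We do not decide whether the convergence holds for all $\lambda^2d>1$. We also do not prove that $\alpha(1)$ is a barrier for efficient algorithms, which is the hardness half of the prediction.

The proof of Theorem \ref{thm:main} goes as follows. We hold a small fraction of the factors in reserve. At each stage we have side information that separates the labels into classes, and we consider the sum of the squared posterior covariances between the root and all other vertices. If this sum is finite, a contraction argument shows that a vanishing density of seeds is useless, so Belief Propagation already has the required accuracy. If it is infinite, we place the covariances in a sparse matrix and square it about $\log_2\log_2 n$ times, inserting reserve factors in the middle each time. The signal grows doubly exponentially and yields an estimate that splits a class. This can happen at most $q-1$ times.

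Several ingredients have earlier counterparts. Held-out edges are used in \cite{CRV,HS}, and matrices built from linearized Belief Propagation in \cite{AS,LMR}. The contraction is a version, in a random environment, of the robust reconstruction theorem of Janson and Mossel \cite{JM}. Controlling correlations by varying the amount of side information is an idea of Montanari \cite{Mon}. The dichotomy resembles the finite-size criteria of percolation theory \cite{DT}.

\section{Hints and Fresh Factors}

In this section we set up the information that the algorithm passes from one stage to the next. We then describe the posterior law along a path of the tree.

\subsection{Splitting the Sample}

If each factor is assigned independently to one of several parts, then given $\sigma$ the parts are independent samples whose weights add up to $1$. Fix $t<1$. We call a part of weight $t$ the \emph{main graph} $G$ and keep the rest in reserve. A sample from the reserve is \emph{fresh} if it has not yet been examined.

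Let $G_R(u)$ be the ball of radius $R$ about $u$, where vertices in a common factor are adjacent. We use two standard consequences of the branching process approximation (see, for example, \cite{BJR} for graphs; the exploration is the same for factors). First, the empirical law of the balls $G_R(u)$ converges in probability to the law of the first $R$ levels of $T_t$. This includes the labels and any vertex marks that are independent given the labels. Second, $n^{-1}\sum_u|G_R(u)|^2$ converges in probability to a finite limit. By Cauchy--Schwarz, with high probability
\begin{equation}\label{eq:spread}
\Big|\bigcup_{u\in S}G_R(u)\Big|\le C_R\sqrt{|S|\,n}\qquad\text{for all } S\subset[n].
\end{equation}

\subsection{Hints}

\begin{defn}
A \emph{hint channel} is a stochastic matrix $W(y\mid i)$, with $i\in[q]$ and $y$ in a finite set $\cY$, whose entries are positive and whose distinct rows are linearly independent. Two labels are in the same \emph{class} if their rows are equal. Let $\cC\subset L^2(p)$ consist of the functions that are constant on classes, and let $\cT=\cC^\perp$. The orthogonal projections are $\Pi_\cC$ and $\Pi_\cT$.
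\end{defn}

So $\cT$ consists of the functions with mean zero on each class. Multiplication by an element of $\cC$ preserves both spaces. By linear independence, the functions $W(y\mid\cdot)$ span $\cC$. Hence for each class $c$ there is $h_c:\cY\to\R$ with
\begin{equation}\label{eq:unbiased}
\sum_yW(y\mid i)h_c(y)=\one_c(i).
\end{equation}

\emph{Ideal hints} are variables $H^\circ_u\sim W(\cdot\mid\sigma_u)$ which, given $\sigma$, are independent of each other and of $G$. A vector $H\in\cY^n$ consists of \emph{$\zeta$-hints} if it differs from $H^\circ$ in at most $\zeta n$ places. These places may depend on anything except the fresh samples.

\subsection{Relays}

Hints let us turn fresh factors into fresh edges. Let $\cI$ be the finite set of indices $m$ consisting of a type $\omega$, an ordering of the $k$ positions, and letters $y_3,\dots,y_k\in\cY$. Writing $\psi$ for $\psi_\omega$ with its arguments reordered, put
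\begin{align*}
Q_m(i,j)&=\sum_{x_3,\dots,x_k}\psi(i,j,x_3,\dots,x_k)\prod_{l=3}^kp(x_l)W(y_l\mid x_l),\\
(B_mf)(i)&=\sum_jQ_m(i,j)p(j)f(j).
\end{align*}
The family of operators $B_m$ on $L^2(p)$ is closed under adjoints. In a block model every $Q_m$ equals $Q/2$.

Given a fresh sample of weight $\epsilon$, the \emph{relay} $A_m$ is the following $n\times n$ matrix. Its entry $A_m(u,v)$ counts the factors of type $\omega$ whose reordered tuple is $(u,v,w_3,\dots,w_k)$, with $H_{w_l}=y_l$ for all $l$. Given $\sigma$ and $H$, the entries are independent, and
\begin{equation}\label{eq:relay}
A_m(u,v)\sim\mathrm{Pois}\big(\epsilon\hat Q_m(\sigma_u,\sigma_v)/n\big).
\end{equation}
Here $\hat Q_m$ is defined like $Q_m$, with $p(x)W(y\mid x)$ replaced by the empirical frequency of $(\sigma_w,H_w)=(x,y)$. With high probability, $\hat Q_m=Q_m+O(\zeta)+o(1)$ for all $\zeta$-hints.

\begin{defn}
The channel $W$ is \emph{equitable} if $B_m\cC\subset\cC$ for every $m$. For $\xi\in\R^n$, let $\bar\xi(i)$ be the average of $\xi$ over the vertices with label $i$. A vector $\xi\in[\frac12,1]^n$ is \emph{$c_0$-informative} if $\|\Pi_\cT B_m\bar\xi\|\ge c_0$ for some $m$.
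\end{defn}

If $W$ is equitable then, by taking adjoints, each $B_m$ also preserves $\cT$. We will see in Section \ref{sec:induction} that an informative vector produces hints with more classes.

\begin{lemma}\label{lem:noneq}
If $W$ is not equitable, there are $c_0,\zeta_0>0$ and $\phi:\cY\to[\frac12,1]$ such that, with high probability, $(\phi(H_u))_u$ is $c_0$-informative for all $\zeta_0$-hints $H$.
\end{lemma}

\begin{proof}
As $\phi$ varies, the functions $f_\phi=\sum_y\phi(y)W(y\mid\cdot)$ span $\cC$. So $\Pi_\cT B_mf_\phi\ne0$ for some $\phi$ and $m$. For $\xi_u=\phi(H_u)$ we have $\bar\xi=f_\phi+O(\zeta_0)+o(1)$.
\end{proof}

\subsection{The Posterior Along a Path}

Give each vertex of $T_t$ an ideal hint. For a parameter $\theta\in(0,1)$, declare each vertex \emph{active} independently with probability $\theta$, and let $I_v$ be the indicator that $v$ is inactive. Let $Y$ consist of $T_t$, the set of active vertices, and their hints. Let $Y_R$ be its restriction to the first $R$ levels.

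Write $\mu_v$ for the posterior law of $\sigma_v$ computed from the part of $Y$ in the subtree of $v$, with prior $p$. Let $e$ be a child factor of $u$, reordered so that its vertices are $u,v_2,\dots,v_k$. Its message is
\begin{equation}\label{eq:message}
\mathcal L_e(i)=\sum_{x_2,\dots,x_k}\psi(i,x_2,\dots,x_k)\prod_{l=2}^k\mu_{v_l}(x_l).
\end{equation}
This lies between the smallest and the largest weight. By Bayes' rule,
\begin{equation}\label{eq:bp}
\mu_u(i)\ \propto\ p(i)\,e^{-\deg(i)}\,W(H_u\mid i)^{1-I_u}\prod_e\mathcal L_e(i),
\end{equation}
where $\deg(i)$ is the expected number of child factors of a vertex with label $i$. These identities hold for finite depth, and pass to the infinite tree by martingale convergence.

\begin{lemma}\label{lem:path}
Suppose that $W$ is equitable and that $|v|=\ell\ge1$. There are functions $g_0,\dots,g_\ell\in\cC$ and operators $P_1,\dots,P_\ell$ in the span of the $B_m$, depending on $Y$ and $v$, such that
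\[ \E[f(\sigma_\rho)g(\sigma_v)\mid Y]=\langle f,\ g_0P_1g_1\cdots P_\ell\, g_\ell\, g\rangle_{L^2(p)} \]
for all $f,g$. In particular, this vanishes if one of $f,g$ is in $\cC$ and the other is in $\cT$. The same holds for $Y_R$ when $R\ge\ell$.
\end{lemma}

\begin{proof}
The functions $W(y\mid\cdot)$ span $\cC$. So equitability says that integrating all but one argument of a weight against $p$ times functions in $\cC$ gives a function in $\cC$. Thus $\deg\in\cC$. By \eqref{eq:message}, \eqref{eq:bp} and induction on the depth, every $\mathcal L_e$ and every $\mu_v/p$ is in $\cC$.

Now sum the posterior over all vertices off the path from $\rho$ to $v$. Each vertex of the path is left with $p$ times a function in $\cC$. Each factor of the path is left with its weight, integrated in $k-2$ arguments against $p$ times functions in $\cC$. This is a linear combination of the kernels $Q_m$, which gives the formula. Every operator in the product preserves $\cC$ and $\cT$.
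\end{proof}

\section{Contraction at Finite Susceptibility}

We now compare the posterior given $Y$ with the posterior given $Y$ and the seeds. We first show that they agree as $s\to0$ if the posterior covariances are square summable. We then show that summability can only fail in a direction that would split a class.

\subsection{Measuring Dependence}

For a law $\nu$ on $[q]^2$ with marginals $\nu_1,\nu_2$, let
\[ \kappa(\nu)=\sum_{i,j}|\nu(i,j)-\nu_1(i)\nu_2(j)|. \]
This is at most $2$ and is Lipschitz in $\nu$. To \emph{tilt} $\nu$ by a positive function is to multiply by it and normalize.

\begin{lemma}\label{lem:tilt}
Let $\ell$ be a positive function of one coordinate. Tilting by $\ell$ multiplies $\kappa$ by at most $2(\max\ell/\min\ell)^2$. It changes the marginal of the other coordinate by at most $\kappa(\nu)\max|\ell-1|/\min\ell$ in $\ell^1$.
\end{lemma}

\begin{proof}
Let $\ell$ depend on the second coordinate, and let $\nu^j$ be the law of the first coordinate given that the second is $j$. Since $\kappa(\nu)=\sum_j\nu_2(j)\|\nu^j-\nu_1\|_1$, we have
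\[ \kappa(\nu)\le\sum_{j,j'}\nu_2(j)\nu_2(j')\|\nu^j-\nu^{j'}\|_1\le2\kappa(\nu). \]
The tilt fixes each $\nu^j$ and multiplies $\nu_2(j)$ by at most $\max\ell/\min\ell$. This proves the first claim. The change in $\nu_1(i)$ is $\sum_j(\nu(i,j)-\nu_1(i)\nu_2(j))(\ell(j)-1)$ divided by $\sum_j\nu_2(j)\ell(j)$, which proves the second.
\end{proof}

\begin{defn}
Let $\kappa(v)$ be the value of $\kappa$ at the law of $(\sigma_\rho,\sigma_v)$ given $Y$. Set
\[ \chi_L=\E\sum_{|v|=L}\kappa(v)^2,\qquad \chi=\sum_{L\ge1}\chi_L. \]
We call $\chi$ the \emph{susceptibility}.
\end{defn}

\subsection{Contraction Property}

\begin{prop}\label{prop:stable}
If $\chi<\infty$, then $\E\max_i\Prob(\sigma_\rho=i\mid Y)\ge\alpha(t)$.
\end{prop}

\begin{proof}
Let $\tilde\mu_\rho$ be the posterior law of $\sigma_\rho$ given $Y$ and the seeds of depth less than $h$. Put $D_h=\E\|\tilde\mu_\rho-\mu_\rho\|_2^2$, so that $D_0=0$. We will prove that
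\begin{equation}\label{eq:contract}
D_{h+L+1}\le\big(C\chi_L+C_L\sqrt{D_h}\big)D_h+C_Ls
\end{equation}
for all $h$ and $L\ge1$. Here $C$ does not depend on $L$, and neither constant depends on $h$ or $s$.

List the child factors of the vertices at level $L$ in an independent random order, and let $N$ be their number. For such a factor $e$, with parent $u$ and children $v_2,\dots,v_k$, consider the seeds in the first $h$ levels of the subtrees of its children. Revealing them changes $\mu_{v_l}$ to $\tilde\mu_{v_l}$. Put
\[ \Delta_e=\sum_l\|\tilde\mu_{v_l}-\mu_{v_l}\|_2. \]
Condition on all the data outside these subtrees and on the labels of the $v_l$. Each subtree is then a copy of the whole tree with a given root label. As $p$ is positive, the conditional second moment of $\Delta_e$ is at most $CD_h$.

Reveal the seeds one factor at a time. The posterior of $\sigma_\rho$ is then a martingale. By \eqref{eq:message}, the step at $e$ tilts the law of $\sigma_u$ by a function $\ell$ with $|\ell-1|\le C\Delta_e$ and $\ell\ge1/C$. Let $\kappa_e$ be the dependence $\kappa$ between $\sigma_\rho$ and $\sigma_u$ just before this step, computed with $e$ and everything below it deleted from the tree. Restoring $e$ is a tilt by $\mathcal L_e$, which is bounded above and below. So by both parts of Lemma \ref{lem:tilt}, the martingale increment has norm at most $C\kappa_e\Delta_e$. Since $\kappa_e$ depends only on data outside the subtrees below $e$, the squared increments have total expectation at most
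\[ CD_h\,\E\sum_e\kappa_e^2. \]

Define $\kappa_e^0$ like $\kappa_e$, but with no seeds revealed. Each earlier step $e'$ moved the joint law of $(\sigma_\rho,\sigma_u)$ by at most $C\Delta_{e'}$. Hence
\[ \E\sum_e\kappa_e^2\le\E\sum_e(\kappa_e^0)^2+C\,\E\Big[N\sum_{e'}\Delta_{e'}\Big]\le\E\sum_e(\kappa_e^0)^2+C\,\E[N^2]\sqrt{D_h}. \]
The child factors of $u$, with their subtrees, form a Poisson process of total mass $\deg(\sigma_u)$. The Mecke formula therefore gives
\[ \E\sum_e(\kappa_e^0)^2=\E\sum_{|u|=L}\deg(\sigma_u)\kappa(u)^2\le C\chi_L. \]

Finally, reveal the seeds of depth at most $L$. With probability at least $1-C_Ls$ there are none, and the posterior does not change. Orthogonality of martingale increments now gives \eqref{eq:contract}.

Choose $L$ with $C\chi_L\le1/4$. If $s$ is small enough that $C_L\sqrt{2C_Ls}\le1/4$, induction gives $D_h\le2C_Ls$ for all multiples $h$ of $L+1$. Letting $h\to\infty$, we obtain
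\[ \alpha(t,s)\le\E\max_i\Prob(\sigma_\rho=i\mid Y,\text{ seeds})\le\E\max_i\mu_\rho(i)+\sqrt{2C_Ls}. \]
Now let $s\to0$.
\end{proof}

\subsection{Locating an Infinite Susceptibility}

\begin{prop}\label{prop:dichotomy}
Suppose that $W$ is equitable. There is $\theta\in(0,1)$ for which one of the following holds.
\begin{enumerate}
\item The susceptibility is finite.
\item There are classes $c,c'$, indices $m,m'\in\cI$, and unit vectors $f',g'\in\cT$ such that $f=\one_cB_m^*f'$ and $g=\one_{c'}B_{m'}^*g'$ satisfy
\begin{equation}\label{eq:infinite}
\E\sum_{v\ne\rho}I_\rho I_v\,\E[f(\sigma_\rho)g(\sigma_v)\mid Y]^2=\infty.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
The function $\Phi(\theta)=\E\|\mu_\rho\|_2^2$ is nondecreasing. Choose $\theta$ at which it has a finite derivative.

Activate each inactive vertex with a small probability $\epsilon$. The increase $\Phi(\theta+(1-\theta)\epsilon)-\Phi(\theta)$ is the mean squared change of the posterior. It is at least the mean squared change caused by the new hints in the first $L$ levels. Keep only the event that there is exactly one such hint, divide by $\epsilon$, and let $\epsilon\to0$ and then $L\to\infty$. By Fatou's lemma,
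\[ \E\sum_vI_v\,\big\|\Prob(\sigma_\rho\in\cdot\mid Y,H_v)-\mu_\rho\big\|_2^2\le\Phi'(\theta). \]
If $v$ is inactive, \eqref{eq:unbiased} gives
\[ \mathrm{Cov}\big(\one_{\{\sigma_\rho=i\}},\one_c(\sigma_v)\mid Y\big)=\E\big[(\Prob(\sigma_\rho=i\mid Y,H_v)-\mu_\rho(i))\,h_c(H_v)\mid Y\big]. \]
So by Cauchy--Schwarz, for every $f$ and every $g\in\cC$,
\begin{equation}\label{eq:classfinite}
\E\sum_{v\ne\rho}I_v\,\mathrm{Cov}(f(\sigma_\rho),g(\sigma_v)\mid Y)^2<\infty.
\end{equation}

Suppose that $\chi=\infty$. The hints at $\rho$ and $v$ are bounded tilts, and the activation of these two vertices is independent of everything else. Lemma \ref{lem:tilt} therefore gives $\E\sum_{v\ne\rho}I_\rho I_v\kappa(v)^2=\infty$. By Lemma \ref{lem:path}, the covariance vanishes for $f\in\cC$ and $g\in\cT$, and it equals $\E[f(\sigma_\rho)g(\sigma_v)\mid Y]$ for $f,g\in\cT$. Together with \eqref{eq:classfinite}, this shows that \eqref{eq:infinite} holds for some $f,g\in\cT$.

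It remains to put $f$ and $g$ in the stated form. The space $\cT$ is the sum of the spaces $\cT_c$ of its elements supported on a class $c$. The orthogonal complement in $\cT_c$ of the functions $\one_cB_m^*f'$, for $m\in\cI$ and $f'\in\cT$, consists of the functions killed by every $B_m$. Multiplying such a function by an element of $\cC$ only rescales it. So by Lemma \ref{lem:path} it contributes zero in either argument of $\E[f(\sigma_\rho)g(\sigma_v)\mid Y]$; for the first argument we use closure under adjoints. The claim follows by bilinearity.
\end{proof}

\section{Amplification by Repeated Squaring}

Throughout this section $W$ is equitable and \eqref{eq:infinite} holds. We first build a sparse matrix whose signal exceeds its typical row norm by a large constant factor. We then amplify this advantage by a recursion, and round the result to an informative vector.

We identify $L^2(p)$ with $\R^q$ through the orthonormal basis $\one_{\{i\}}/\sqrt{p(i)}$. Let $n_i$ be the number of vertices with label $i$. The $n\times q$ matrix $X(u,i)=\one_{\{\sigma_u=i\}}/\sqrt{n_i}$ has orthonormal columns. Put
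\[ \hat B_m(i,j)=\frac{\sqrt{n_in_j}}{n}\hat Q_m(i,j),\qquad \hat B=\Big(\sum_m\hat B_m^\tp\hat B_m\Big)^{1/2},\qquad B=\Big(\sum_mB_m^*B_m\Big)^{1/2}. \]
By \eqref{eq:relay}, a relay of weight $\epsilon$ has mean $\epsilon X\hat B_mX^\tp$. The matrix $B$ commutes with $\Pi_\cC$ and $\Pi_\cT$, and $\hat B$ is arbitrarily close to $B$ when $\zeta$ is small and $n$ is large.

For an $n\times n$ matrix $M$, define $Z=\hat BX^\tp MX\hat B$ and $z=\|Z\|$, where $\|\cdot\|$ is the operator norm. We track the three ratios
\[ \varphi(M)=\frac{\|M\|_F}{\sqrt n\,z},\qquad U(M)=\frac{\max\{\|MX\hat B\|_F,\|M^\tp X\hat B\|_F\}}{z},\qquad y(M)=\frac{\|Z\Pi_\cC\|}{z}. \]
These quantities involve $\sigma$ and appear only in the analysis. The first compares noise with signal. The last measures how much of the signal is already known.

\subsection{The Initial Matrix}

\begin{lemma}\label{lem:initial}
For every $\varphi_*>0$ there are $\bar U\ge1$, $\zeta_0>0$, and a matrix $M_0$ computed from $G$, $H$ and the active set, with the following property. With high probability, for all $\zeta_0$-hints,
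\[ \varphi(M_0)\le\varphi_*,\qquad U(M_0)\le\bar U,\qquad y(M_0)\le1/4. \]
The matrix $M_0$ can be constructed, and it or its transpose applied to a vector, in $O(n)$ operations.
\end{lemma}

\begin{proof}
Take $c,c',m,m',f',g',f,g$ from Proposition \ref{prop:dichotomy}. Fix $L$, $R\ge2L$ and $R'$. On the tree, for $1\le|v|\le L$, put
\[ \gamma(\rho,v)=I_\rho I_v\,\E[f(\sigma_\rho)g(\sigma_v)\mid Y_R] \]
if the first $R$ levels have at most $R'$ vertices. In all other cases put $\gamma(\rho,v)=0$. By the tower property,
\[ K:=\E\sum_v\gamma(\rho,v)^2=\E\sum_v\gamma(\rho,v)f(\sigma_\rho)g(\sigma_v). \]
By \eqref{eq:infinite} and martingale convergence, $K$ can be made arbitrarily large by choosing $L$, then $R$, then $R'$.

Define $\gamma(u,v)$ on $G$ by applying the same rule to $G_R(u)$, with value $0$ if this ball is not a tree. Let $\nu=\E\sum_v\gamma(\rho,v)\one_c(\sigma_\rho)\one_{c'}(\sigma_v)$, and set
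\[ M_0(u,v)=h_c(H_u)\Big(\gamma(u,v)-\frac{\nu}{n\,p(c)p(c')}\Big)h_{c'}(H_v). \]
Each row of $\gamma$ has at most $R'$ nonzero entries. So does each column, since $\gamma(u,v)\ne0$ implies $G_L(v)\subset G_R(u)$. Hence $M_0$ is a sparse matrix plus a matrix of rank one, and $\|M_0\|$ is bounded by a constant.

Suppose first that the hints are ideal. When $\gamma(u,v)\ne0$, both $u$ and $v$ are inactive, so their hints are not used in computing $\gamma$. By \eqref{eq:unbiased} and local convergence, $X^\tp M_0X$ converges in probability to the operator $N$ given by
\[ \langle f_1,Ng_1\rangle=\E\sum_v\gamma(\rho,v)\,(\one_cf_1)(\sigma_\rho)\,(\one_{c'}g_1)(\sigma_v)-\nu\,\frac{\langle\one_c,f_1\rangle\langle\one_{c'},g_1\rangle}{p(c)p(c')}. \]
Let $g_1\in\cC$. If $f_1\in\cC$, the two terms cancel. If $f_1\in\cT$, both vanish, the first by Lemma \ref{lem:path}. Thus $N\Pi_\cC=0$, and so $BNB\Pi_\cC=0$.

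On the other hand, $\langle B_m^*f',NB_{m'}^*g'\rangle=K$. Since $B_m^*B_m\preceq B^2$, we can write $B_m=O_mB$ with $\|O_m\|\le1$, and likewise for $m'$. Hence $\|BNB\|\ge K$. Finally, $\|M_0\|_F^2/n\le C_0K+o(1)$, where $C_0$ depends only on $h_c$ and $h_{c'}$.

By \eqref{eq:spread}, passing to $\zeta_0$-hints changes at most $C_R\sqrt{\zeta_0}\,n$ rows of the sparse part. It changes the vectors in the rank one part in at most $\zeta_0n$ places. So for small $\zeta_0$ we have $z\ge K/2$, $\|M_0\|_F^2\le2C_0Kn$ and $y(M_0)\le1/4$. Thus $\varphi(M_0)\le\sqrt{8C_0/K}$, which is at most $\varphi_*$ for large $K$. The bound on $U(M_0)$ follows from the bound on $\|M_0\|$.
\end{proof}

\subsection{The Recursive Formula}

Fix $\beta\in(0,1)$. For $j\ge0$ and $m\in\cI$, form two relays $A_{j,m}$ and $A'_{j,m}$ from separate fresh samples of weight $\epsilon_j=\beta2^{-j}/(4|\cI|)$. The total weight is at most $\beta$. Define
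\begin{equation}\label{eq:square}
R_j=\epsilon_j^{-2}\sum_mA_{j,m}^\tp A'_{j,m},\qquad M_{j+1}=M_j^\tp R_jM_j,
\end{equation}
and let $J=\lceil\log_2\log_2n\rceil$. In this subsection we condition on $\sigma$, $H$ and $M_0$.

\begin{lemma}\label{lem:noise}
We have $R_j=X\hat B^2X^\tp+\Xi_j$, where for all fixed matrices $S,S'$,
\[ \E\|S\,\Xi_jS'\|_F^2\le\frac{C4^j}{\beta^2n}\|S\|_F^2\|S'\|_F^2. \]
The constant $C$ depends only on the model and $W$.
\end{lemma}

\begin{proof}
Write $A_{j,m}/\epsilon_j=P+V$ and $A'_{j,m}/\epsilon_j=P+V'$, where $P=X\hat B_mX^\tp$ has bounded norm. The entries of $V$ and $V'$ are independent and centered, with variance at most $v=C/(\epsilon_jn)$. Expanding the square gives $\E\|SVS'\|_F^2\le v\|S\|_F^2\|S'\|_F^2$, and the same holds for $V^\tp$ and $V'$.

The terms $P^\tp P$ sum over $m$ to $X\hat B^2X^\tp$. The remaining terms are $V^\tp P$, $P^\tp V'$ and $V^\tp V'$. The first two contribute at most $Cv\|S\|_F^2\|S'\|_F^2$. For the third we apply the bound twice, once with the identity matrix, and get $v^2n\|S\|_F^2\|S'\|_F^2$.
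\end{proof}

\begin{prop}\label{prop:square}
For every $\beta,\delta\in(0,1)$ there is $\varphi_*>0$ such that the following holds for each fixed $\bar U\ge1$ and all large $n$. If $M_0$ satisfies the three bounds of Lemma \ref{lem:initial}, then with probability at least $1-\delta$,
\[ \varphi(M_{J+1})\le5\bar U^2/\sqrt n,\qquad y(M_{J+1})\le1/2. \]
\end{prop}

\begin{proof}
Write $Z_j,z_j,\varphi_j,U_j,y_j$ for the quantities attached to $M_j$. Let $F_j=M_jX\hat B$ and $F_j'=M_j^\tp X\hat B$. From \eqref{eq:square},
\begin{align*}
Z_{j+1}&=Z_j^\tp Z_j+F_j^\tp\Xi_jF_j, & F_{j+1}&=F_j'Z_j+M_j^\tp\Xi_jF_j,\\
M_{j+1}&=F_j'F_j'^{\,\tp}+M_j^\tp\Xi_jM_j, & F_{j+1}'&=F_j'Z_j+M_j^\tp\Xi_j^\tp F_j.
\end{align*}
The matrix $\Xi_j$ is independent of $M_j$. Put $\Lambda_j=\Lambda3^j$. By Lemma \ref{lem:noise} and Markov's inequality, each of the four noise terms satisfies
\[ \|S\,\Xi_jS'\|_F\le\Lambda_jn^{-1/2}\|S\|_F\|S'\|_F \]
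except with probability $C\beta^{-2}\Lambda^{-2}(4/9)^j$. Choose $\Lambda\ge1$, depending only on $C,\beta,\delta$, so that all these bounds hold for all $j$ with probability at least $1-\delta$. Set $\varphi_*=1/(16\Lambda)$.

Let $e_j=\Lambda_jU_j^2/\sqrt n$ and $w_j=\Lambda_j\varphi_j$. Since $\|Z_j^\tp Z_j\|=z_j^2$, we have $z_{j+1}\ge(1-e_j)z_j^2$. The four identities then give
\begin{equation}\label{eq:rec}
\varphi_{j+1}\le\frac{U_j^2/\sqrt n+\Lambda_j\varphi_j^2}{1-e_j},\qquad U_{j+1}\le U_j\frac{1+w_j}{1-e_j},\qquad y_{j+1}\le\frac{y_j+e_j}{1-e_j}.
\end{equation}
We claim that for $j\le J$,
\[ U_j\le2\bar U,\qquad e_j\le n^{-1/3},\qquad w_j\le\tfrac18\,2^{-2^j}+8n^{-1/3}. \]
The second bound follows from the first, because $3^J=O(\log^2n)$. The first and third hold at $j=0$. Suppose that the bounds hold up to $j$. By \eqref{eq:rec},
\[ w_{j+1}\le4(e_j+w_j^2)\le4n^{-1/3}+\tfrac18\,2^{-2^{j+1}}+512n^{-2/3}, \]
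which gives the third bound at $j+1$. Also $\sum_{i\le j}w_i\le\frac18+o(1)$ and $\sum_{i\le j}e_i=o(1)$, so $U_{j+1}\le\bar Ue^{1/8+o(1)}\le2\bar U$. This proves the claim.

As $2^{2^J}\ge n$, we have $w_J\le9n^{-1/3}$. One more application of \eqref{eq:rec} gives
\[ \varphi_{J+1}\le\frac{4\bar U^2n^{-1/2}+81n^{-2/3}}{1-n^{-1/3}}\le\frac{5\bar U^2}{\sqrt n}. \]
Finally, $y_{J+1}\le y_0+o(1)\le1/2$.
\end{proof}

\subsection{Rounding}

\begin{prop}\label{prop:unstable}
For every $\beta,\delta\in(0,1)$ there are $c_0,\zeta_0>0$ and an algorithm that uses $G$, $H$ and a fresh sample of weight $\beta$, with the following property. For $(\sigma,G,H^\circ)$ outside an event of probability $o(1)$, and for all $\zeta_0$-hints, with probability at least $1-\delta$ it returns a $c_0$-informative vector in $O(n\log n)$ operations.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:square} with $\delta/3$, and then Lemma \ref{lem:initial} with the resulting $\varphi_*$. Write $M,Z,z$ for the objects at step $J+1$. The constants $c_1,c_2,\dots>0$ below depend on $\bar U$, $\delta$, the model and $W$, but do not change if $\zeta_0$ is decreased.

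Since $y(M)\le1/2$, there is a unit vector $w\in\cT$ with $\|Zw\|\ge z/2$. Also $\|M\|_F\le5\bar U^2z$. So $b=X\hat Bw$ satisfies $\|Mb\|_2\ge c_1\|M\|_F$, and the entries of $b$ are at most $C/\sqrt n$ in absolute value.

Draw a standard Gaussian vector $\mathsf g\in\R^n$ and compute $M^\tp\mathsf g$. Its inner product with $b$ is Gaussian with variance $\|Mb\|_2^2$, and its expected squared norm is $\|M\|_F^2$. So with probability at least $1-\delta/3$, the unit vector $x$ in its direction satisfies $|x^\tp b|\ge c_2$.

Let $\tilde x_u$ be $\sqrt n\,x_u/\Gamma$ clipped to $[-1,1]$, for a constant $\Gamma$. Then
\[ \|x-\Gamma\tilde x/\sqrt n\|_1\le\sum_u|x_u|\one_{\{|x_u|>\Gamma/\sqrt n\}}\le\sqrt n/\Gamma. \]
For large $\Gamma$ it follows that $|\tilde x^\tp b|\ge c_3\sqrt n$. Let $\bar x\in L^2(p)$ consist of the averages of $\tilde x$ over each label, so that $X^\tp\tilde x/\sqrt n=\bar x+o(1)$. Decrease $\zeta_0$ until $\|\hat B-B\|\le c_3/3$. Then $|\langle w,B\bar x\rangle|\ge c_3/2$, and hence
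\[ \sum_m\|\Pi_\cT B_m\bar x\|^2=\sum_m\|B_m\Pi_\cT\bar x\|^2=\|B\Pi_\cT\bar x\|^2=\|\Pi_\cT B\bar x\|^2\ge c_3^2/4. \]
Since $B_m$ maps constants into $\cC$, the vector $\xi=(3+\tilde x)/4$ is $c_0$-informative for some constant $c_0>0$.

The matrices $M_j$ are never formed. By \eqref{eq:square}, applying $M_{j+1}$ or its transpose takes two applications of $M_j$ or its transpose, and $O(n)$ further operations for the sparse relays. So computing $M^\tp\mathsf g$ costs $O(2^Jn)=O(n\log n)$.
\end{proof}

\section{The Algorithm}

We now assemble the two cases. We then explain how to choose from the resulting list, and finish with the symmetric model.

\subsection{Induction on the Number of Classes}\label{sec:induction}

\begin{prop}\label{prop:induct}
For every hint channel $W$ and $\beta,\delta\in(0,1)$, there are $\zeta>0$ and an algorithm that uses $G$, $H$ and a fresh sample of weight $\beta$, with the following property. For $(\sigma,G,H^\circ)$ outside an event of probability $o(1)$, and for all $\zeta$-hints, with probability at least $1-\delta$ it returns, in $O(n\log n)$ operations, a list of $O(1)$ labelings of which one has accuracy at least $\alpha(t)-\delta$.
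\end{prop}

\begin{proof}
Suppose first that $W$ is equitable and that the first alternative of Proposition \ref{prop:dichotomy} holds. By Proposition \ref{prop:stable} and martingale convergence, there is $R$ such that the most likely root label given $Y_R$ is correct with probability at least $\alpha(t)-\delta/4$. Apply this rule to every ball $G_R(u)$ that is a tree with at most $R'$ vertices, and label the other vertices arbitrarily. For large $R'$ and ideal hints, the accuracy is at least $\alpha(t)-\delta/2$ with high probability. By \eqref{eq:spread}, passing to $\zeta$-hints changes at most $\delta n/2$ outputs when $\zeta$ is small.

This case always applies when $W$ has $q$ classes, since then $\cT=\{0\}$. We treat the other cases by downward induction on the number of classes. By Lemma \ref{lem:noneq} or Proposition \ref{prop:unstable}, using weight $\beta/3$ we obtain a $c_0$-informative vector $\xi$ with probability at least $1-\delta/3$.

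For each $m\in\cI$, form a fresh relay $A_m$ of weight $\epsilon=\beta/(3|\cI|)$. Keep each factor counted in $A_m(u,v)$ with probability $\xi_v$, and let $N_{u,m}$ be the number kept in row $u$. Given $\sigma$ and everything examined so far, the $N_{u,m}$ are independent Poisson variables with means $r_m(\sigma_u)$, where
\[ r_m(i)=\frac{\epsilon}{n}\sum_v\hat Q_m(i,\sigma_v)\xi_v=\epsilon(B_m\bar\xi)(i)+O(\zeta)+o(1). \]
So there is $c_1>0$ such that, for all small $\zeta$, the array $r$ lies in the compact set
\[ \cR=\Big\{r\in[c_1,1/c_1]^{\cI\times[q]}:\ \max_m\|\Pi_\cT r_m\|\ge c_1\Big\}. \]

For $r\in\cR$, let $W_r$ be the channel that, on input $i$, outputs a sample of $W(\cdot\mid i)$ together with independent variables $\min\{\mathrm{Pois}(r_m(i)),q\}$ for $m\in\cI$. Truncated Poisson laws with at most $q$ distinct means are linearly independent, by the Vandermonde determinant. Tensor products preserve linear independence. Hence $W_r$ is a hint channel, and it has more classes than $W$. By induction it has an algorithm for the parameters $\beta/3$ and $\delta/3$, with some tolerance $\zeta_r$.

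Cover $\cR$ by finitely many of the sets
\[ \Big\{r':\sum_m\|r'_m-r_m\|_\infty<\zeta_r/4\Big\}, \]
with centers $r^1,\dots,r^\ell$. Decrease $\zeta$ so that it is at most each $\zeta_{r^l}/2$. Run all $\ell$ algorithms, using the hints $(H_u,(\min\{N_{u,m},q\})_m)$ and the remaining sample of weight $\beta/3$, and return the union of their lists.

To see that this succeeds, fix $l$. Given the past, couple each $N_{u,m}$ optimally with a variable $N^l_{u,m}\sim\mathrm{Pois}(r^l_m(\sigma_u))$, independently over $u$ and $m$. The conditional law of $N^l$ depends only on $\sigma$. So $H^\circ$ and the truncation of $N^l$ together form ideal hints for $W_{r^l}$. There are finitely many $l$. Hence, for $(\sigma,G,H^\circ)$ outside an event of probability $o(1)$, all the exceptional events of the $\ell$ algorithms are avoided with conditional probability $1-o(1)$.

Now let $l$ be such that the true array $r$ lies in the $l$th set of the cover. With probability $1-o(1)$, the arrays $N$ and $N^l$ differ at no more than $\zeta_{r^l}n/2$ vertices. Our hints are then $\zeta_{r^l}$-hints for $W_{r^l}$, and the $l$th algorithm succeeds with probability at least $1-\delta/3$. The total failure probability is at most $2\delta/3+o(1)$.
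\end{proof}

The procedure is summarized in Algorithm \ref{alg}. The case that applies, the local rules and the finite covers depend on the model and on $t,\beta,\delta$, but not on $n$.

\begin{algorithm}[ht]
\caption{$\mathrm{Recover}(W,H,\beta)$}\label{alg}
\uIf{$W$ is not equitable}{
$\xi_u\leftarrow\phi(H_u)$ for every $u$\;
}
\uElseIf{the susceptibility is finite}{
\Return the labeling given by Belief Propagation on the balls $G_R(u)$\;
}
\Else{
Build $M_0$, and draw the relays of \eqref{eq:square} with total weight at most $\beta/3$\;
Compute $M_{J+1}^\tp\mathsf g$ for a Gaussian vector $\mathsf g$, and round it to $\xi$\;
}
Use $\xi$ and fresh relays to extend $H$ to hints $H'$\;
\Return the union of $\mathrm{Recover}(W_{r^l},H',\beta/3)$ over the centers $r^l$ of the cover\;
\end{algorithm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $t<1$ with $\alpha(t)\ge\alpha(1-)-\delta/4$. Apply Proposition \ref{prop:induct} to the channel with a single letter, with $\beta=(1-t)/2$ and error $\delta/4$. This gives the list. By Hoeffding's inequality, a constant number of labeled random vertices estimates the accuracy of every entry to within $\delta/4$, with probability at least $1-\delta/4$. Return the entry with the best estimate.
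\end{proof}

\subsection{Choosing a Partition Without Labels}\label{sec:select}

\begin{proof}[Proof of Theorem \ref{thm:sbm}]
Orient the edges of the block model at random, and compare it with the sample of weight $1$ for $\psi=Q/2$. Let $Q_{\max}$ be the largest entry of $Q$. Given $\sigma$, the probability of a simple graph with edge set $E$ is at most $\exp(Q_{\max}|E|/n+Q_{\max}/2)$ times its probability in the Poisson model. With high probability $|E|\le Q_{\max}n$. So failure probabilities grow by at most a constant factor plus $o(1)$. As $\delta$ is arbitrary, we may work in the Poisson model, and the first claim follows.

For the second claim, it suffices to estimate the accuracy up to permutation of each entry $\tau$ of the list. Let $b(i,j)$ be the fraction of vertices with $\sigma_u=i$ and $\tau_u=j$. The quantity to estimate is
\[ \mathrm{ag}(b)=\max_{\pi}\sum_jb(\pi(j),j), \]
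where $\pi$ ranges over permutations of $[q]$. A fresh sample of weight $\epsilon=(1-t)/2$ remains. In it, count for each $u$ and $j$ the edges from $u$ to vertices $v$ with $\tau_v=j$. With high probability, the empirical law of these count vectors is within $o(1)$ in total variation of
\[ \mathsf P_b=\sum_ip(i)\bigotimes_j\mathrm{Pois}\big(\tfrac\epsilon2(Qb)(i,j)\big). \]

Suppose that $\mathsf P_b=\mathsf P_{b'}$. Comparing generating functions shows that the $i$th rows of $Qb$ and of $Qb'$ have the same law when $i\sim p$. If the subset sums of $p$ are distinct, this forces $Qb=Qb'$, and so $b=b'$. In the symmetric model, it forces $Qb'=SQb=QSb$ for a permutation matrix $S$, and so $b'=Sb$. In both cases $\mathrm{ag}(b)=\mathrm{ag}(b')$.

The nonnegative matrices with entries summing to $1$ form a compact set, on which $\mathsf P_b$ and $\mathrm{ag}(b)$ are continuous. So $\mathrm{ag}(b)$ is a uniformly continuous function of $\mathsf P_b$. We can therefore estimate it to any fixed precision by finding the best fit to the empirical law in a finite net of matrices. Return the entry with the largest estimate.
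\end{proof}

\subsection{The Symmetric Model}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
Choose $t_0<1$ such that $d_0=t_0d$ satisfies $\lambda^2d_0>1$. The tree $T_{t_0}$ has $\mathrm{Pois}(d_0)$ offspring. Let $f$ be a function of the label with mean $0$ and variance $1$. Then $\E[f(\sigma_v)f(\sigma_w)\mid T_{t_0}]=\lambda^{\mathrm{dist}(v,w)}$. Consider the weighted count
\[ S_h=\frac{1}{s(\lambda d_0)^h}\sum_{v\text{ a seed},\ |v|=h}f(\sigma_v). \]
We have $\E[S_hf(\sigma_\rho)]=1$. Grouping pairs of seeds by the depth of their last common ancestor gives
\[ \E S_h^2=s^{-1}(\lambda^2d_0)^{-h}+\sum_{j<h}(\lambda^2d_0)^{-j}. \]
Let $\mu$ be the posterior of $\sigma_\rho$ given the tree and the seeds. By Cauchy--Schwarz, letting $h\to\infty$,
\[ \E\Big(\sum_i\mu(i)f(i)\Big)^2\ge\eta_0:=1-\frac1{\lambda^2d_0}. \]
Also $\max_i\mu(i)\ge\sum_i\mu(i)^2\ge\frac1q+\frac1q\big(\sum_i\mu(i)f(i)\big)^2$. Hence $\alpha(t_0,s)\ge(1+\eta_0)/q$ for every $s>0$.

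By symmetry, the most likely label, with ties broken at random, is distributed as the true label kept with some probability and otherwise replaced by a uniform label. The bound above says that this probability is at least $\eta=\eta_0/(q-1)$. By adding noise we can make it exactly $\eta$.

For $t\in[t_0,1)$, apply this estimator to the subtree of each vertex on level $m$ of $T_t$, after thinning the subtree to weight $t_0$. This produces independent noisy labels on level $m$ with parameter $\eta$. So for every $s>0$, $\alpha(t,s)$ is at least the analogue of $\tilde E_m(\eta)$ on $T_t$. For fixed $m$, that analogue is continuous in $t$. Letting $s\downarrow0$ and then $t\uparrow1$ gives $\alpha(1-)\ge\tilde E_m(\eta)$. Finally, $Q$ is invertible because $a\ne b$, so Theorem \ref{thm:sbm} applies.
\end{proof}

\end{document}
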